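\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Proof}{\noindent{\it Proof.\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title[Round Spheres Locally Maximize the Girth]{Round Spheres Locally Maximize the Girth from Dimension Five On}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sch\"affer conjectured that the girth of a normed space of dimension at least three is at most $2\pi$, with equality only for inner product spaces. Duality and the Brunn--Minkowski theory are used to prove this for every space that has a single five-dimensional subspace or quotient within a fixed Banach--Mazur distance of Euclidean space. No smoothness is assumed. The same methods show that, from dimension six on, Euclidean space is a strict local maximum for the Holmes--Thompson area of the unit sphere.
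\end{abstract}

\maketitle

\section{Introduction}

The {\it girth\/} of a normed space is twice the infimum of the lengths of the curves that run along its unit sphere from some point to the antipode of that point. Sch\"affer \cite{Schaffer} conjectured that it is unchanged by duality, and this was proved by \'Alvarez Paiva \cite{Alvarez}. The other conjecture of Sch\"affer singled out in \cite{Alvarez} is the following.

\begin{conjecture}
If $\dim X\geq 3$, then $\girth(X)\leq 2\pi$, and equality forces $X$ to be an inner product space.
\end{conjecture}

We prove it on a whole neighbourhood of Euclidean space in the Banach--Mazur compactum of each dimension $n\geq5$. In fact, it is enough that the space be nearly Euclidean in five directions.

\begin{theorem*}
There is an $\varepsilon>0$ such that the conjecture holds for every normed space, of finite or infinite dimension, in which some quotient of some subspace is at Banach--Mazur distance less than $1+\varepsilon$ from $\ell_2^5$.
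\end{theorem*}

By Dvoretzky's theorem, the hypothesis is automatic in large and in infinite dimension. We also show that Euclidean space is a strict local maximum for the Holmes--Thompson area of the unit sphere when $n\geq6$, whereas in each dimension $2\leq n\leq5$ some unit sphere has larger area than the round one.

These results fall short of the full conjecture. They say nothing about the girth in dimensions three and four, or about low-dimensional spaces far from Euclidean, and the number $\varepsilon$ is not effective. Five is the exact limit of the averaging method used here: the mean second variation of length is positive on quartic perturbations for $n=3,4$, and vanishes on them for $n=5$ (lemma~\ref{variation}).

The closest earlier result I know is Bernig's theorem \cite{Bernig} that Faifman's {\it quotient\/} girth \cite{Faifman} is at most $2\pi$. That invariant is a lower bound for the girth, so it gives no information in the direction we need. Averaging over the closed geodesics of the round metric is a familiar way to prove local systolic inequalities for smooth deformations (see \cite{AB}). A Banach--Mazur neighbourhood, however, contains polytopes, for which the second variation does not approximate the true change in length. We control such rough perturbations with the maximal function, as Alfonseca, Nazarov, Ryabogin and Yaskin \cite{ANRY} did for two problems of Busemann and Petty, and with a simple case of the averaging lemmas of kinetic theory \cite{GLPS}.

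Here is the plan. A norm on $\R^5$ close to the Euclidean one has four numbers $r_1,\dots,r_4$ that measure its roughness, and duality reverses their order. We steer a curve along the unit sphere so that its velocity is as short as possible modulo a plane. This saves an amount $r_2$ of length, but the curve drifts sideways in a way we cannot predict. A local form of Brunn's theorem on parallel sections shows that no drift can use up the saving, provided $r_2>0$ and $r_3\leq r_2$. By the theorem of \'Alvarez Paiva we may assume the second inequality.

\section{Short review of convexity and averaging}

The references for this section are \cite{Schneider} and \cite{EG}. Let $n\geq3$, let $S\subset\R^n$ be the Euclidean unit sphere, and let $G=SO(n)$ be the space of frames $g=(x,v,e_3,\dots,e_n)$. The symbol $\E$ and all $L^p$ norms refer to the invariant probability measures. The frame $g_t$ is obtained from $g$ by replacing $x$ and $v$ with
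$$
x_t=x\cos t+v\sin t,\qquad v_t=v\cos t-x\sin t ,
$$
and $D$ is the derivative along this flow. A function $\phi$ on $S$ is extended to be homogeneous of degree zero. It gives two functions on $G$, namely $\phi=\phi(x)$ and $\phi(v)$, with $D\phi(x)=\nabla\phi(x)\cdot v$ and $D\phi(v)=-\nabla\phi(v)\cdot x$.

A {\it Minkowski norm\/} $N$ is one whose unit sphere is smooth with positive principal curvatures. We write $N(y)=|y|e^{f(y)}$. On $S$ we then have
\begin{equation}\label{convex}
I+\Hess f+df\otimes df>0 .
\end{equation}
For $z\in S$ and a subspace $W\subset z^\perp$, put
$$
f(z;W)=\log\min_{\zeta\in W}N(z+\zeta),
$$
and let $m_k$ be the mean of $f(z;W)$ over all such pairs with $\dim W=k$. Let $W'$ be the orthogonal complement of $W$ in $z^\perp$. For the dual norm, the Hahn--Banach theorem gives
\begin{equation}\label{dual}
f^*(z;W')=-f(z;W),\qquad m_k^*=-m_{n-1-k}.
\end{equation}
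We shall use the following functions on $G$, where $0\leq k\leq n-2$ and $W_k$ is the span of $e_3,\dots,e_{k+2}$:
$$
\Psi_k=f(v;W_k),\quad H=f(x;\R v),\quad \theta=\arctan Df,\quad Y=\arctan DH .
$$

Along an orbit of the flow, $e^{-f}$ and $e^{-H}$ are the radial and support functions of a plane section of the unit ball. The Gauss map of the section is the increasing diffeomorphism $s=t+\theta(t)$, and
$$
Y(s)=\theta(t),\qquad H(s)=f(t)-\log\cos\theta(t).
$$
Substituting $dt=(1-Y')\,ds$ and integrating by parts, we find for any $C^1$ function $\Phi$ that
\begin{gather}
\int_0^\tau\Phi(t+\theta(t))\,dt\doteq\int_0^\tau(\Phi+\Phi'Y), \label{plane1}\\
\int_0^\tau\theta^2\doteq\int_0^\tau Y^2\doteq2\int_0^\tau(f-H). \label{plane2}
\end{gather}
The last relation follows from \eqref{plane1} with $\Phi=H$. For small $\theta$, the errors are $O(\int\theta^4+\int Y^4)$ in that relation, together with boundary terms. The boundary terms vanish if $\tau=2\pi$. In general they are bounded by the sum of the values of $\theta^2+Y^2$ at $0$ and $\tau$, multiplied by $C\|\Phi'\|_\infty$ in \eqref{plane1} and by $C\|\theta\|_\infty$ in \eqref{plane2}. To see this, note that monotonicity of the Gauss map gives $|Y(s)|\leq|\theta(t)|+|Y(t)|$ for $s$ between $t$ and $t+\theta(t)$.

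\begin{lemma}\label{maximal}
Let $F$ be smooth on $S$, with $|\nabla F|\leq1$ and $\Hess F\geq-2I$. Let $M$ be the Hardy--Littlewood maximal function of $|\nabla F|$, so that $\|M\|_2\leq C\|\nabla F\|_2$. The following hold for every small $\kappa>0$.

{\rm(a)} For all $x,x'\in S$, \ $|\nabla F(x')|\leq M(x')\leq\kappa|x-x'|+C_\kappa M(x)$.

{\rm(b)} If $x$ and $x'$ are random points of $S$, with $x$ uniformly distributed, and $A$ is any event, then
$$
\E\,1_A|\nabla F(x')-\nabla F(x)|^2\leq C\kappa\|\nabla F\|_2^2+C\kappa^{-2}\,\E\,1_A|x'-x|^2 .
$$
\end{lemma}

\Proof
In local coordinates $F$ becomes convex on adding a fixed quadratic form. The interior gradient estimate for convex functions and the Poincar\'e inequality therefore give, on small caps,
\begin{gather*}
|\nabla F(y)|\leq C\avg_{B(y,s)}|\nabla F|+Cs,\\
\osc_{B(y,s)}\nabla F\leq Cs\avg_{B(y,2s)}(\Delta F+2n).
\end{gather*}
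Let $r=\dist(x,x')$. A cap about $x'$ of radius at least $r$ lies in a cap about $x$ of twice that radius. On $B(x',r)$ we use the first estimate with $s=\kappa r/C$. This proves (a).

Now cover $S$ by caps $B_i=B(x_i,M(x_i))$ whose fifths are disjoint. By (a), $M$ is comparable to $M(x_i)$ on $3B_i$. For $x\in B_i$, the oscillation of $\nabla F$ on $B(x,\kappa M(x))$ is thus at most $CM(x_i)$. By the second estimate and the divergence theorem, its integral over $B_i$ is at most
$$
C\kappa M(x_i)\int_{2B_i}(\Delta F+2n)\leq C\kappa M(x_i)|B_i| .
$$
Hence its mean square over $S$ is at most $C\kappa\|M\|_2^2$. If $x'$ lies outside $B(x,\kappa M(x))$, then (a) bounds both gradients by $C|x'-x|/\kappa$.
\qed

\begin{lemma}\label{averaging}
Let $w$ be a continuous function on $G$.

{\rm(a)} If $A_j$ is bounded and $B_j$ tends weakly to zero in $L^2(S)$, then $\E[w\,A_j(x)B_j(x_t)]\to0$ for every $t\notin\pi{\mathbb Z}$.

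{\rm(b)} The operator $B\mapsto\int_0^\tau w(g_t)B(x_t)\,dt$ from $L^2(S)$ to $L^2(G)$ is compact.
\end{lemma}

\Proof
Conditioning on $(x,x_t)$ replaces $w$ by a continuous function of this pair. We approximate it by sums of products and absorb the factors in $A_j$ and $B_j$, so that we may take $w=1$. By the Funk--Hecke formula, the eigenvalues of the resulting bilinear form are the normalized Gegenbauer polynomials $P_l(\cos t)$, and these tend to zero. For (b), expand the square of the norm and use (a) with dominated convergence.
\qed

\section{Norms that approach the Euclidean norm}

\begin{definition}
A sequence of Minkowski norms $N_j$ is {\it admissible\/} if $\|f_j\|_\infty\to0$, if $\delta_j:=\|\nabla f_j\|_2>0$, and if $f_j/\delta_j$ converges in $L^2(S)$ to a function $\phi$ orthogonal to all quadratic forms.
\end{definition}

The limit $\phi$ is even, belongs to the Sobolev space $W^{1,2}$, and has no spherical harmonics of degree less than four. It may be zero. We drop the index $j$ and pass to subsequences freely. For functions, an error $o(1)$ is uniform, an error $o(\delta)$ is measured in $L^2$, and an error $o(\delta^2)$ is measured in $L^1$.

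By \eqref{convex}, $\nabla f=o(1)$, and lemma~\ref{maximal} applies to $f$. From now on $M$ is the maximal function of $|\nabla f|$. For $z\in S$ and small vectors $c,c'$,
\begin{equation}\label{lip}
|f(z+c)-f(z+c')|\leq C\bigl(M(z)+|c|+|c'|\bigr)|c-c'| .
\end{equation}
The minimizer in the definition of $f(z;W)$ is $o(1)$ and satisfies $|\zeta|\leq2|\nabla f(z+\zeta)|$. By lemma~\ref{maximal}(a),
\begin{equation}\label{minimizer}
|\zeta|\leq CM(z),\qquad 0\leq f(z)-f(z;W)\leq CM(z)^2 .
\end{equation}
Differentiating at the minimizer, we obtain for a unit infinitesimal rotation $\partial$ of the pair $(z,W)$
\begin{equation}\label{rotation}
|\partial f(z;W)|\leq CM(z),\qquad |\partial f(z;W)|\leq CM(z)^2\ \mbox{ if }\partial z=0 .
\end{equation}

Thus $H/\delta\to\phi(x)$ and $\Psi_k/\delta\to\phi(v)$ in $L^2(G)$, and the derivatives converge weakly. Applying \eqref{plane2} with $\tau=2\pi$ to the quotient by $W_{k-1}$ gives, for $1\leq k\leq n-1$,
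\begin{equation}\label{rough}
\begin{split}
d_k&:=\lim\frac{m_{k-1}-m_k}{\delta^2}=\tfrac12\|D\phi\|_2^2+r_k,\\
r_k&:=\lim\tfrac12\|D\Psi_{k-1}/\delta-D\phi(v)\|_2^2 .
\end{split}
\end{equation}
Notice that $r_1=0$ if and only if $f/\delta\to\phi$ strongly in $W^{1,2}$, and that $\phi\neq0$ in this case.

\begin{lemma}\label{AF}
Every admissible sequence satisfies $r_1\leq3r_2$.
\end{lemma}

\Proof
Let $V(\cdot,\cdot,\cdot)$ be the mixed volume with $n-3$ Euclidean balls. We regard it as a trilinear form on smooth functions on $S$, normalized by $V(1,1,1)=1$. Integration by parts gives
\begin{gather*}
V(F_1,F_2,1)=\E(F_1F_2-DF_1DF_2),\\
|V(F_1,F_2,\chi)|\leq C\|\chi\|_{C^2}\|F_1\|_{W^{1,2}}\|F_2\|_{W^{1,2}}.
\end{gather*}
The dual unit ball has support function $N$, and its projection to $\R z\oplus W$ has radial function $e^{f(z;W)}$ at $z$. Kubota's formula therefore reads
$$
V(N,N,1)=\E e^{2\Psi_1},\qquad V(N,N,N)=\E e^{3\Psi_2}.
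$$
Put $F=N-1$ and $T=V(F,F,F)$. Expanding both identities, and subtracting a third of the second from half of the first, we get
$$
m_1-m_2=\tfrac12\E(DF)^2-\tfrac13T+o(\delta^2).
$$
Hence $T/\delta^2\to3(r_1-r_2)$.

Let $\chi$ be a partial sum of the harmonic expansion of $\phi$, and put $\psi=F-\delta\chi$. The Alexandrov--Fenchel inequality gives
$$
V(N,\psi,\psi)\,V(N,1,1)\leq V(N,\psi,1)^2=o(\delta^2).
$$
Since $V(N,\psi,\psi)=V(\psi,\psi,1)+T+O(\delta^3)$, it follows that
$$
T\leq\E(D\psi)^2+o(\delta^2)=\delta^2\bigl(2r_1+\|D\phi-D\chi\|_2^2+o(1)\bigr).
$$
Letting $\chi\to\phi$, we obtain $3(r_1-r_2)\leq2r_1$.
\qed

The next lemma says that, on average, the roughness at a point of a great circle is uncorrelated with the roughness at its tangent vector.

\begin{lemma}\label{decorrelation}
For $\Psi=\Psi_k$,
$$
\E[Y\,D\Psi]=\E[\Psi(g_\theta)-\Psi(g)]=\delta^2\,\E[D\phi(x)D\phi(v)]+o(\delta^2).
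$$
\end{lemma}

\Proof
The first equality is \eqref{plane1}. For the second, take a smooth partition of unity on $G$ with supports of diameter at most $\kappa$, and let $w$ be one of its members. Let $\psi$ be the composition of $\Psi$ with a local section of $g\mapsto v$ that stays within $C\kappa$ of the support of $w$. Then $|\nabla\psi|\leq CM$, and $\nabla\psi/\delta\to\nabla\phi$ weakly on the domain of $\psi$. By \eqref{rotation}, replacing $\Psi(g_\theta)-\Psi(g)$ by $\psi(v_\theta)-\psi(v)$ causes an error of at most $C\kappa(M(x)+M(v))^2$. Since $\kappa$ is arbitrary, it suffices to prove
\begin{equation}\label{local}
\delta^{-2}\,\E\,w\,[\psi(v_\theta)-\psi(v)]\longrightarrow\E\,w\,D\phi(x)D\phi(v).
\end{equation}

For $0\leq\lambda\leq1$, let $x^\lambda$ and $v^\lambda$ be the unit vectors along $x+\lambda\nabla f(x)$ and $v-\lambda(Df)x$. They are orthogonal, and $v^1=v_\theta$. Moreover,
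$$
\psi(v_\theta)-\psi(v)=-\int_0^1(\nabla f(x)\cdot v^\lambda)\,(x^\lambda\cdot\nabla\psi(v^\lambda))\,d\lambda+o(\delta^2),
$$
where the integrand is $O(\delta^2)$ in $L^1$, uniformly in $\lambda$.

Fix $\lambda<1$. For each $x$, the map $v\mapsto v^\lambda$ is a diffeomorphism of equators with Jacobian $1+o(1)$. The map $x\mapsto x^\lambda$ has Jacobian
$$
(1+\lambda^2|\nabla f|^2)^{-n/2}\det(I+\lambda\Hess f+\lambda^2df\otimes df),
$$
which by \eqref{convex} is eventually at least $\frac12(1-\lambda)^{n-1}$. So it is a diffeomorphism, and it pushes the vector measure $(\nabla f/\delta)\,dx$ to a measure whose density $A$ is bounded in $L^2$. As $x^\lambda\to x$ uniformly, $A\to\nabla\phi$ weakly.

Average $w$ over $e_3,\dots,e_n$ and change variables. The contribution of $\lambda$ to the left side of \eqref{local} becomes
$$
-\E\,w\,(A(x)\cdot v)\,(x\cdot\nabla\psi(v)/\delta)+o(1).
$$
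By lemma~\ref{averaging}(a) with $t=\pi/2$, this tends to the right side of \eqref{local}. Dominated convergence in $\lambda$ finishes the proof.
\qed

We turn to the second variation. Let $\gamma(x)$ and $\gamma(v)$ be the projections of $\nabla\phi(x)$ and $\nabla\phi(v)$ to $\{x,v\}^\perp$. Along an orbit, write
$$
\phi(x_t)=\sum_{k\ \rm even}\phi_ke^{ikt},\qquad\gamma(x_t)=\sum_{k\ \rm odd}\gamma_ke^{ikt}.
$$
A {\it normal field\/} is a map $a:G\to\R^n$ with $a(g)\perp x,v$ and $a(g_\pi)=-a(g)$. For such a field, put
\begin{align*}
q(\phi,a)={}&\tfrac12(D\phi(x))^2+D\phi(x)D\phi(v)+\tfrac12(\phi(v)-\phi(x))^2\\
&+\tfrac12|Da|^2-\tfrac12|a|^2+\gamma(v)\cdot Da-\gamma(x)\cdot a .
\end{align*}
Let $a_\phi$ be the normal field with Fourier coefficients $a_{\pm1}=0$ and $a_k=(1+ki^{k+1})\gamma_k/(k^2-1)$ for the other odd $k$. It is smooth if $\phi$ is a polynomial, and
\begin{equation}\label{EL}
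D(Da_\phi+\gamma(v))+a_\phi+\gamma(x)=0,\qquad\|a_\phi\|_2+\|Da_\phi\|_2\leq C\|\nabla\phi\|_2 .
\end{equation}
The mean of $q(\phi,a_\phi)$ over the orbit is
$$
Q_\phi=\sum_{k\ \rm even}\Bigl(\frac{k^2}2+k^2i^k+1-i^k\Bigr)|\phi_k|^2-\frac12\sum_{k\ \rm odd}c_k|\gamma_k|^2,
$$
where $c_{\pm1}=0$ and $c_k=(1+ki^{k+1})^2/(k^2-1)$ otherwise.

\begin{lemma}\label{variation}
With $F_k=\E|\phi_k|^2$,
\begin{equation}\label{mean}
\E Q_\phi=-\frac{n-5}2\sum_{k\equiv0\,(4)}k^2F_k-\frac{n-1}2\sum_{k\equiv2\,(4)}(k^2-4)F_k .
\end{equation}
Suppose $\phi\neq0$. If $n\geq6$, then $\E Q_\phi<0$. If $n=5$, then $\E\,wQ_\phi<0$ for some positive, smooth, flow-invariant function $w$ of mean one.
\end{lemma}

\Proof
By continuity it suffices to prove \eqref{mean} for polynomials. The mean of $\phi(Uy)\phi(Uy')$ over $U\in SO(n)$ has the form $P(y\cdot y')$, with $P(\cos t)=\sum F_ke^{ikt}$. Differentiating in $y$ and $y'$ in each direction normal to their plane gives
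$$
\sum\E|\gamma_k|^2e^{ikt}=(n-2)P'(\cos t).
$$
Multiplying by $\sin t$, we find $\E|\gamma_{k-1}|^2-\E|\gamma_{k+1}|^2=2(n-2)kF_k$. By induction, $c_1+c_3+\dots+c_{k-1}$ equals $k/2$ if $k\equiv0\pmod4$, and $(k^2-4)/(2k)$ if $k\equiv2\pmod4$. Summation by parts now yields \eqref{mean}.

The coefficients of $e^{ikt}$ in $P_l(\cos t)$ are positive for $|k|\leq l$, $k\equiv l\pmod 2$. Hence $F_4>0$, and also $F_6>0$ unless $\phi$ is a harmonic quartic. It only remains to treat harmonic quartics for $n=5$. For these,
$$
Q_\phi=48|\phi_4|^2-2|\gamma_3|^2,\qquad\E Q_\phi=0 .
$$
If $x$, respectively $v$, is turned towards a normal vector $e$, the derivative of $\phi_4$ is $\frac12\gamma_3\cdot e$, respectively $-\frac i2\gamma_3\cdot e$. So $\gamma_3=0$ and $Q_\phi>0$ at a maximum of $|\phi_4|$. Thus $Q_\phi\not\equiv0$, and we may take $w=1-\kappa Q_\phi$ with $\kappa>0$ small.
\qed

\section{A construction of short curves}

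In this section $n=5$, $\Psi=\Psi_2$ and $W=W_2$. We fix an admissible sequence and set
$$
\Gamma=\limsup\frac1{\delta^2}\Bigl(\frac{\girth(\R^5,N)}{2\pi}-1\Bigr).
$$

\begin{lemma}\label{length}
Let $u=u_j$ be measurable normal fields, of class $C^1$ along orbits. Suppose that $u$ and $Du$ are $o(1)$ uniformly and $O(\delta)$ in $L^2$. Put $\sigma=\nabla f(x+u)\cdot v$ and
$$
\Lambda=\tfrac12\bigl(\sigma^2+|Du|^2-|u|^2\bigr)+f(v-\sigma x+Du)-f(x+u).
$$
If $w$ is a positive, continuous, flow-invariant function of mean one, then
$$
\Gamma\leq\limsup\delta^{-2}\,\E\,w\Lambda+\tfrac12\E\,w(\phi(v)-\phi(x))^2 .
$$
\end{lemma}

\Proof
Let $\eta=x+u$. Along each orbit, $\eta/N(\eta)$ is a closed symmetric curve on the unit sphere of $N$. Its speed is $N(\xi)/N(\eta)$, where
$$
\xi=v-\rho x+Du-\rho u,\qquad\rho=D\log N(\eta)=\sigma+o(\delta).
$$
Hence $\girth/2\pi\leq\E[wN(\xi)/N(\eta)]$. By \eqref{lip}, the logarithm of the speed is $\Lambda+o(\delta^2)$. It is also $o(1)$, and it equals $\delta(\phi(v)-\phi(x))+o(\delta)$. Now expand the exponential.
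\qed

\begin{proposition}\label{smooth}
If $r_1=0$, then $\Gamma<0$.
\end{proposition}

\Proof
Apply lemma~\ref{maximal}(a) to $f-\delta\chi$, with $\chi$ a polynomial close to $\phi$ and $\kappa$ small. Since $f/\delta$ converges strongly, this shows that $\nabla f(x+c)/\delta\to\nabla\phi(x)$ in $L^2$ for all displacements $c$ that are $o(1)$ uniformly and $O(\delta)$ in $L^2$. The same holds at $v$.

Take $u=\delta a$, with $a$ a smooth normal field. Since $\E\,w(f(v)-f(x))=0$, lemma~\ref{length} gives $\Gamma\leq\E\,wq(\phi,a)$. With $a=a_\chi$ and $\chi\to\phi$ we obtain $\Gamma\leq\E\,wQ_\phi$, and lemma~\ref{variation} applies.
\qed

When $r_1>0$, our curves will drift away from their great circles. We prepare for this by comparing a short arc of a plane section with a displaced copy. The essential point is that one bound serves for all displacements.

For $c\in\R^2$ and a frame $h=(x,v,e_3,e_4,e_5)$, let $c_h\in W$ be the vector with coordinates $c$ in the basis $e_3,e_4$. Let $h^c$ be the frame obtained by rotating $x$ towards $c_h$ through the angle $\delta|c|$. The map $h\mapsto h^c$ is a right translation of $G$. Superscripts $0$ and $1$ will denote values at $h_t$ and $(h^c)_t$, and $\langle\cdot\rangle$ the mean over $0\leq t\leq\tau$. We write
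$$
A\lesssim B\quad\mbox{if}\quad\lim_{\tau\to0}\ \limsup_j\ \delta^{-2}\,\E(A-B)_+=0,
$$
and $A\approx B$ if this holds both ways. The errors in \eqref{plane1} and \eqref{plane2}, divided by $\tau$, are $\approx0$ whenever $\Phi'=o(1)$. Define
$$
R_c(h,t)=\tfrac12(\theta^1)^2+\Psi(h_{t+\theta^1})-\Psi(h_t)-f^1+f^0 .
$$

\begin{lemma}\label{drift}
Let $0<\mu\leq1$. There are functions $U=U_{j,\tau}$ on $G$, with $\|U\|_1=O(\delta^2)$ and
$$
\lim_j\frac{\E U}{\delta^2}=L_\mu:=d_1+\E[D\phi(x)D\phi(v)]+\mu r_3+\frac{(1-\mu)^2}\mu d_1 ,
$$
such that for every $c\in\R^2$
$$
\langle R_c\rangle+\delta^2\bigl(\nabla\phi(x)\cdot c_h-\tfrac12|c|^2\bigr)\lesssim U .
$$
\end{lemma}

\Proof
We first establish three comparisons between the two arcs.

\medskip\noindent
{\it The mean heights.} We have
$$
f^1-f^0=\delta\cos t\int_0^1\nabla f\bigl((h^{\lambda c})_t\bigr)\cdot c_{h^{\lambda c}}\,d\lambda ,
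$$
and each $h^{\lambda c}$ is uniformly distributed. By lemma~\ref{averaging}(b), we may replace $\nabla f$ by $\delta\nabla\phi$ under $\langle\cdot\rangle$. Continuity of translations in $L^2(G)$ then gives
\begin{equation}\label{height}
\langle f^1-f^0\rangle\approx\delta\langle\nabla f^0\cdot c_h\rangle\approx\delta^2\,\nabla\phi(x)\cdot c_h .
\end{equation}

\medskip\noindent
{\it The energies.} Let $B(x)$ be the nearest point to $\nabla f(x)/\delta$ in the ball of radius $K$, and put $T=(B(x)\cdot v)^2$. By lemma~\ref{averaging}(b), the functions $\langle T^0\rangle$ form a precompact subset of $L^2(G)$. Right translations are equicontinuous on such a set, so $\langle T^1-T^0\rangle\to0$.

We have $(Df^i)^2=\delta^2T^i$ for $i=0,1$ outside a set $A$ of pairs $(h,t)$ of probability at most $2/K^2$. Both $|(Df^1)^2-(Df^0)^2|$ and $\delta^2|T^1-T^0|$ are at most
$$
(|\nabla f^0|+|\nabla f^1|)\,|\nabla f^1-\nabla f^0|+o(\delta^2).
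$$
By lemma~\ref{maximal}(b), the integral of this over $A$ is an arbitrarily small multiple of $\delta^2$ when $K$ is large. With \eqref{plane2}, this proves
\begin{equation}\label{energy}
\langle(Y^1)^2\rangle\approx\langle(Y^0)^2\rangle .
\end{equation}

\medskip\noindent
{\it The local Brunn inequality.} Let $s=t+\theta^0(t)$. The gradient of $N$ at $x_t$ is
$$
e^{H^0(s)}\bigl(x_s+\cos\theta^0(t)\,\nabla^\perp f(x_t)\bigr),
$$
where $\nabla^\perp f$ is the component normal to $x$ and $v$. On the other hand, $e^{H^1(s)}$ is the norm of a vector
$$
x_s+\lambda v_s+(\cos s-\lambda\sin s)\bigl(\delta c_h-\tfrac12\delta^2|c|^2x+O(\delta^3)\bigr),\qquad\lambda=o(1).
$$
By convexity, the norm of this vector is at least its scalar product with the gradient. Therefore
\begin{align*}
H^1(s)-H^0(s)\geq{}&\delta\,\nabla f(x_t)\cdot c_h-\tfrac12\delta^2|c|^2\\
&-(C\tau+o(1))\bigl(\delta|\nabla f(x_t)|+\delta^2\bigr),
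\end{align*}
with $C$ depending on $c$. Average over $t$ and use \eqref{plane1} and \eqref{height}:
$$
\langle H^1-H^0+(Y^1-Y^0)Y^0\rangle\gtrsim\langle f^1-f^0\rangle-\tfrac12\delta^2|c|^2 .
$$
Since $\langle H^i\rangle\approx\langle f^i-\frac12(Y^i)^2\rangle$ by \eqref{plane2}, this says that
\begin{equation}\label{brunn}
\langle(Y^1-Y^0)^2\rangle\lesssim\delta^2|c|^2 .
\end{equation}

\medskip\noindent
{\it Conclusion.} By \eqref{plane1}, \eqref{plane2} and the three comparisons, the quantity to be estimated is
$$
\lesssim\bigl\langle\tfrac12(Y^0)^2+Y^1D\Psi-\tfrac12(Y^1-Y^0)^2\bigr\rangle ,
$$
where $D\Psi$ is evaluated at $h_t$. Put $X=D\Psi-\delta D\phi(v)$. We have
$$
\langle\delta D\phi(v_t)(Y^1-Y^0)\rangle\approx0 .
$$
Indeed, as $\tau\to0$ we may replace $D\phi(v_t)$ by its value at $t=0$. For fixed $\tau$, the mean $\langle Y^1-Y^0\rangle$ is $o(\delta)$, because $Y=DH+o(\delta)$ and $H^1-H^0=o(\delta)$. Consequently
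$$
\langle Y^1D\Psi\rangle\approx\langle Y^0D\Psi-(1-\mu)XY^0+X(Y^1-\mu Y^0)\rangle .
$$
Now $X(Y^1-\mu Y^0)\leq\frac\mu2X^2+\frac1{2\mu}(Y^1-\mu Y^0)^2$, while \eqref{energy} gives
$$
\langle(Y^1-\mu Y^0)^2\rangle\approx\mu\langle(Y^1-Y^0)^2\rangle+(1-\mu)^2\langle(Y^0)^2\rangle .
$$
The terms in $(Y^1-Y^0)^2$ cancel, and the inequality holds with
$$
U=\Bigl\langle\tfrac12(Y^0)^2+Y^0D\Psi-(1-\mu)XY^0+\frac\mu2X^2+\frac{(1-\mu)^2}{2\mu}(Y^0)^2\Bigr\rangle .
$$
Since $Y/\delta\to D\phi(x)$ weakly, lemma~\ref{decorrelation} gives $\E XY=o(\delta^2)$. The limit of $\E U/\delta^2$ now follows from that lemma and \eqref{rough}.
\qed

\begin{proposition}\label{main}
For every $0<\mu\leq1$,
$$
\Gamma\leq\E Q_\phi-r_2+\mu r_3+\frac{(1-\mu)^2}\mu d_1 .
$$
\end{proposition}

\Proof
Let $\chi$ be a partial sum of the harmonic expansion of $\phi$, and define the smooth normal fields
$$
a=a_\chi,\qquad p=Da+P_W\nabla\chi(v),
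$$
where $P_W$ is the orthogonal projection to $W$. Let $h=\Theta(g)=(y,z,\bar e_3,\bar e_4,\bar e_5)$ be the Gram--Schmidt orthonormalization of $(x+\delta a,v+\delta p,e_3,e_4,e_5)$, and let $\bar W$ be the span of $\bar e_3$ and $\bar e_4$.

The maps $\Theta$ are diffeomorphisms of $G$ that depend smoothly on $\delta$ and reduce to the identity at $\delta=0$. Change variables, use the strong convergence of $\Psi/\delta$ and $f/\delta$, and integrate by parts. This gives
\begin{equation}\label{shift}
\delta^{-2}\,\E[\Psi(h)-f(y)]\longrightarrow-d_1-d_2+\E[\nabla\phi(v)\cdot p-\nabla\phi(x)\cdot a].
\end{equation}

\medskip\noindent
{\it Construction of the curves.} We look for a field $u=\delta a+b$ with $b\in W$. Given $g$ and a vector $b\in W$ with $|b|\leq\frac14$, put $\sigma=\nabla f(x+\delta a+b)\cdot v$, and let $\zeta\in\bar W$ minimize $N(z-\sigma y+\zeta)$. Along each orbit we solve
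\begin{equation}\label{ode}
Db=P_W\zeta+\delta(p-Da),\qquad b(g_\pi)=-b(g).
\end{equation}
The right side is continuous, uniformly $o(1)$, and odd under $(g,b)\mapsto(g_\pi,-b)$. On functions that change sign after time $\pi$, the inverse of $D$ is the compact operator $\frac12\int_{t-\pi}^t$. Schauder's theorem therefore gives a solution. The solution sets are compact and have closed graph, so the measurable selection theorem, applied over a Borel cross-section of the orbits, makes $b$ a measurable normal field.

By \eqref{minimizer} and lemma~\ref{maximal}(a),
$$
|Db|\leq\tfrac1{10}|b|+C\bigl(M(x)+M(v)+\delta(|a|+|Da|+|p|)\bigr).
$$
Hence the maximum $\bar b$ of $|b|$ on an orbit is at most a constant times the orbit mean of the bracket. This has two consequences. First, $\|\bar b\|_2+\|Db\|_2\leq C\delta$, with $C$ independent of $\chi$. Second, by lemma~\ref{averaging}(b), the functions $\bar b^2/\delta^2$ are uniformly integrable.

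By \eqref{ode}, the vector $Z=z-\sigma y+\zeta$ equals $v-\sigma x+Du+o(\delta)$, and $\zeta=Du-\delta p+o(\delta)$. By the choice of $\zeta$,
$$
f(Z)=\Psi(h_{\arctan\sigma})+\tfrac12\log(1+\sigma^2)-\tfrac12\log(1+\sigma^2+|\zeta|^2).
$$
So, using \eqref{lip}, the function $\Lambda$ of lemma~\ref{length} is
\begin{equation}\label{Lambda}
\Lambda=R+\Psi(h)-f(y)-\tfrac12|u|^2+\delta\,p\cdot Du-\tfrac12\delta^2|p|^2+o(\delta^2),
\end{equation}
where
$$
R=\tfrac12\sigma^2+\Psi(h_{\arctan\sigma})-\Psi(h)-f(x+u)+f(y).
$$

\medskip\noindent
{\it The cost of the drift.} We claim that
\begin{equation}\label{cost}
\E R\leq\delta^2L_\mu+\tfrac12\E|b|^2-\delta\,\E[\nabla\phi(x)\cdot b]+o(\delta^2).
\end{equation}
In this step the constants may depend on $\chi$. Let $\kappa>0$. By uniform integrability, there is a measurable map $c:G\to\R^2$, with values in a finite set independent of $j$, such that $\delta|c|\leq|b|$ and $\|b-\delta c_g\|_2\leq\kappa\delta$.

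Choose $(g,t)$ at random in $G\times[0,\tau]$. Let $h=\Theta(g)$ and $c=c(g)$, let $x_t^1$ be the first vector of $(h^c)_t$, and put $e=(x+u)(g_t)-x_t^1$. The bound on $Db$ and the smoothness of $a$ and $p$ show that, for large $j$,
$$
\|e\|_2+\|\dist(\Theta(g_t),h_t)\|_2\leq\beta^2\delta,\qquad\beta^2:=C(\kappa+\tau).
$$
Put $m=M(x_t)+M(v_t)+\bar b+\delta$, so that $\|m\|_2=O(\delta)$.

We must also compare $\sigma(g_t)$ with $\theta^1$. Up to $o(\delta)$, these are the derivatives at $\lambda=0$ of $f(x^1_{t+\lambda}+e)$ and $f(x^1_{t+\lambda})$. Both functions have second derivative at least $-C$, and they differ by at most $Cm|e|$ for $|\lambda|\leq s:=\beta\delta$. Comparing derivatives with difference quotients, we see that the two derivatives differ by at most
$$
Df^1(t+s)-Df^1(t-s)+Cs+Cm|e|/s .
$$
The mean in $t$ of the first difference is at most $4s\|\nabla f\|_\infty/\tau$. Hence $\|\sigma(g_t)-\theta^1\|_1\leq C\beta\delta$ for large $j$.

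The event $A$ on which $|\sigma(g_t)-\theta^1|>\sqrt\beta\,\delta$ thus has probability at most $C\sqrt\beta$. On $A$, we compare the gradients of $f$ at $x_t^1+e$ and at $x^1_t$ with its gradient at the uniformly distributed point $x_t$. Both displacements are at most $C(\bar b+\delta)$. Lemma~\ref{maximal}(b) and uniform integrability show that
$$
\limsup_j\|\sigma(g_t)-\theta^1\|_2/\delta\longrightarrow0\qquad\mbox{as }\beta\to0 .
$$

By \eqref{lip} and \eqref{rotation},
$$
|R(g_t)-R_c(h,t)|\leq Cm\bigl(|\sigma(g_t)-\theta^1|+|e|+\dist(\Theta(g_t),h_t)\bigr)+o(\delta^2).
$$
Therefore $\E R=\E\langle R(g_t)\rangle$ differs from $\E\langle R_c\rangle$ by a multiple of $\delta^2$ that tends to zero with $\beta$. Now apply lemma~\ref{drift} to each of the finitely many values of $c$, noting that the law of $h$ has density $1+O(\delta)$. Letting $j\to\infty$, then $\tau\to0$, and then $\kappa\to0$, we obtain \eqref{cost}.

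\medskip\noindent
{\it The balance.} Insert \eqref{shift} and \eqref{cost} in \eqref{Lambda}. The terms in $|b|^2$ cancel. By \eqref{EL} for $\chi$, the terms linear in $b$ add up to
$$
-\delta\,\E[(\nabla\phi(x)+a+Dp)\cdot b]=\delta\,\E[(\nabla\chi-\nabla\phi)(x)\cdot b]\leq C\delta^2\|\nabla\chi-\nabla\phi\|_2 .
$$
Let $\chi\to\phi$. With $a=a_\phi$ and $p=Da+P_W\gamma(v)$, lemma~\ref{length} gives
\begin{align*}
\Gamma\leq{}&L_\mu-d_1-d_2+\tfrac12\E(\phi(v)-\phi(x))^2\\
&+\E\bigl[(\gamma(v)+Da)\cdot p-\tfrac12|p|^2-\tfrac12|a|^2-\gamma(x)\cdot a\bigr].
\end{align*}
Finally,
$$
(\gamma(v)+Da)\cdot p-\tfrac12|p|^2=\tfrac12|Da|^2+\gamma(v)\cdot Da+\tfrac12|P_W\gamma(v)|^2 .
$$
Since $\dim W=2$, the mean of the last term is $\|D\phi\|_2^2$. As $d_2=\frac12\|D\phi\|_2^2+r_2$, the bound is the one stated.
\qed

\section{Sch\"affer's conjecture near Euclidean space}

\begin{theorem}\label{five}
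There are constants $\varepsilon_0,c_0>0$ with the following property. If $N$ is any norm on $\R^5$ for which $\|f\|_\infty\leq\varepsilon_0$ and $f$ is orthogonal on $S$ to all quadratic forms, then
$$
\girth(\R^5,N)\leq2\pi-c_0\|\nabla f\|_2^2 .
$$
\end{theorem}

\Proof
We use two known facts: the girth is continuous in the Banach--Mazur distance \cite{Schaffer}, and every normed space has the same girth as its dual \cite{Alvarez}.

If the theorem fails, there are norms as in the statement with $\|f_j\|_\infty\to0$, with $\delta_j>0$, and with girth greater than $2\pi-\delta_j^2/j$. Every norm can be approximated on $S$ by Minkowski norms, both uniformly and in $W^{1,2}$. Taking sufficiently close approximations and using Rellich's theorem, we obtain an admissible sequence such that $\Gamma\geq0$ along every subsequence.

The dual sequence has the same properties. Indeed, \eqref{dual} and \eqref{minimizer} give $f^*/\delta\to-\phi$, while \eqref{rotation}, applied to both norms, shows that $\|\nabla f^*\|_2$ is comparable to $\delta$. Duality exchanges $m_1-m_2$ with $m_2-m_3$. So, passing to the dual if necessary, we may assume that $r_3\leq r_2$.

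If $r_2=0$, then $r_1=0$ by lemma~\ref{AF}, and $\Gamma<0$ by proposition~\ref{smooth}. If $r_2>0$, then proposition~\ref{main} and the inequality $\E Q_\phi\leq0$ give
$$
\Gamma\leq-(1-\mu)r_2+\frac{(1-\mu)^2}\mu d_1 ,
$$
which is negative for $\mu$ slightly less than one. Either way we have a contradiction.
\qed

The orthogonality hypothesis is only a choice of coordinates. Suppose that $\|f\|_\infty\leq\varepsilon$ and that $A$ is a small symmetric matrix. On $S$,
$$
\log N(e^Ax)=Ax\cdot x+O(|A|^2)+O(\varepsilon).
$$
By Brouwer's theorem, the projection of this function to the quadratic forms vanishes for some $A=O(\varepsilon)$. Hence there is an $\varepsilon>0$ such that
\begin{equation}\label{punctured}
1<d(E,\ell_2^5)<1+\varepsilon\quad\Longrightarrow\quad\girth(E)<2\pi ,
\end{equation}
where $d$ is the Banach--Mazur distance.

\begin{theorem}
Suppose that some quotient $E$ of a subspace of the normed space $X$ satisfies $d(E,\ell_2^5)<1+\varepsilon$. Then $\girth(X)\leq2\pi$, with equality if and only if $X$ is an inner product space.
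\end{theorem}

\Proof
Inner product spaces have girth $2\pi$, so we assume that $X$ is not one. The girth of a space is at most that of each of its subspaces.

Suppose first that $E\subset X$. If $E$ is not Euclidean, \eqref{punctured} applies. Otherwise, the parallelogram law fails in some five-dimensional subspace $E'\subset X$. Join $E$ to $E'$ by a path in the Grassmannian of $E+E'$. The distance to $\ell_2^5$ is continuous along the path, so \eqref{punctured} applies to one of its points.

In general, $E$ is a quotient of a subspace $X_1\subset X$. If $X_1$ is an inner product space, it contains $\ell_2^5$ and we are in the first case. If it is not, the first case applies to $E^*\subset X_1^*$, and
$$
\girth(X)\leq\girth(X_1)=\girth(X_1^*)<2\pi .
$$
\qed

Dvoretzky's theorem \cite{Dvoretzky} provides an $n_0$ such that every normed space of dimension at least $n_0$ has a subspace at distance less than $1+\varepsilon$ from $\ell_2^5$.

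\begin{corollary}
Sch\"affer's conjecture holds in all dimensions $n\geq n_0$ and in infinite dimension.
\end{corollary}

\section{The area of the unit sphere}

Let $K$ be the unit ball of $N$, let $K^\circ$ be its polar, and let $\omega_k$ be the volume of the Euclidean $k$-ball. The Holmes--Thompson area of the unit sphere is
$$
{\mathcal A}(N)=\frac1{\omega_{n-1}}\int_{\partial K}\operatorname{vol}_{n-1}(K^\circ|\nu^\perp)\,dS ,
$$
where $\nu$ is the unit normal and the bar denotes orthogonal projection. Like the girth, it is invariant under duality \cite{HT}. The problem of finding its extreme values is discussed in \cite{AT}.

\begin{theorem}
For $n\geq6$, Euclidean space is a strict local maximum of ${\mathcal A}$ in the Banach--Mazur compactum. For $2\leq n\leq5$, it is not the global maximum.
\end{theorem}

\Proof
Consider an admissible sequence in dimension $n\geq3$. In radial coordinates, $dS=e^{-(n-1)f}\sqrt{1+|\nabla f|^2}\,dx$. The map $v\mapsto v_\theta$ takes the unit sphere of $x^\perp$ to that of $\nu^\perp$, with a Jacobian $J=1+O(|\nabla f|^2)$ of mean one. Computing the volume of the projection in polar coordinates, we get
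$$
\frac{{\mathcal A}(N)}{n\omega_n}=\E\Bigl[J\sqrt{1+|\nabla f|^2}\;e^{(n-1)(f(v_\theta;\{v_\theta,\nu\}^\perp)-f(x))}\Bigr].
$$
By \eqref{rotation}, $f(v_\theta;\{v_\theta,\nu\}^\perp)=\Psi_{n-2}(g_\theta)+o(\delta^2)$. Expand the integrand, and use lemma~\ref{decorrelation} together with $(n-1)d_1=\frac12$. This gives
\begin{align*}
\lim\frac{{\mathcal A}(N)/(n\omega_n)-1}{(n-1)\delta^2}
={}&-\sum_{k=2}^{n-2}d_k+\E[D\phi(x)D\phi(v)]\\
&+\frac{n-1}2\,\E(\phi(v)-\phi(x))^2\\
={}&\E Q_\phi-\sum_{k=2}^{n-2}r_k ,
\end{align*}
where the last equality follows from Parseval's identity, \eqref{rough} and \eqref{mean}.

Let $n\geq6$. If $r_2>0$, the limit is negative. If $r_2=0$, then $r_1=0$ and $\phi\neq0$, and the limit is negative by lemma~\ref{variation}. Since ${\mathcal A}$ is continuous, the approximation and the choice of coordinates in the previous section give the first assertion.

For $n=3,4$, take $f=\delta\phi$ with $\phi$ a harmonic quartic. Then every $r_k$ vanishes, and the limit is positive by \eqref{mean}. For $n=5$, take $K=B^4\times[-1,1]$. The contribution of its two bases to $\omega_4{\mathcal A}$ is $2\omega_4^2=\pi^4/2$, and that of its side is $4\pi^2\cdot2\pi/3$. The Euclidean value of $\omega_4{\mathcal A}$ is $4\pi^4/3$, so the ratio is $3/8+2/\pi>1$. For $n=2$, the square has perimeter $8>2\pi$.
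\qed

\end{document}
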